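\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Non-uniqueness in the Calder\'on problem for real-analytic conductivities: invisibility without degeneracy or interior singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in every dimension $n\geq 3$ the full Dirichlet-to-Neumann map at zero frequency does not determine a scalar conductivity that is real-analytic in the open domain and lies between two positive constants. Given a smooth bounded domain with connected boundary and a compact subset $X$, we construct a single operator which is the Dirichlet-to-Neumann map of: \\
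\textbf{1.} (Scalar case) a family of such conductivities that is dense among the positive continuous functions on $X$. \\
\textbf{2.} (Riemannian case) a uniformly elliptic metric, smooth in the interior, on every compact connected manifold with the same boundary.

Thus no amount of interior regularity gives uniqueness for uniformly elliptic coefficients, and not even the topology is determined.
\end{abstract}

\noindent\textit{Keywords}. Calder\'on problem, singular metrics, invisibility, electrical networks.

\noindent\textit{2020 Mathematics Subject Classification}. Primary 35R30; Secondary 35J25, 58J32.

\tableofcontents

\section{Introduction and model}

How singular must a metric be before boundary measurements cease to determine it? Daud\'e, Kamran and Nicoleau \cite{DKN1} answered this question for warped products. We take it up here without any symmetry assumption, and begin by fixing the setting.

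Let $\Omega\subset\R^n$ be a bounded domain with smooth boundary. A \emph{conductivity} will always be a measurable scalar function lying between two positive constants. Its Dirichlet-to-Neumann (DN) map $\Lambda_\gamma:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ is the symmetric operator defined by
\begin{equation}\label{DN}
\langle\Lambda_\gamma h,h\rangle=\min\Big\{\int_\Omega\gamma|\nabla u|^2\,dx:\ u\in H^1(\Omega),\ u_{|\partial\Omega}=h\Big\}.
\end{equation}
The minimizer solves $\operatorname{div}(\gamma\nabla u)=0$. A metric $g$ on a compact manifold with boundary is \emph{uniformly elliptic} if it lies between two constant multiples of a smooth metric. Its DN map $\Lambda_g$ is defined in the same way from $\int|du|_g^2\,dVol_g$. For $n\geq3$, the conductivity $\gamma$ corresponds to $g=\gamma^{2/(n-2)}dx^2$. Calder\'on's problem asks whether $\Lambda_\gamma$ determines $\gamma$, and whether $\Lambda_g$ determines the manifold and its metric up to an isometry fixing the boundary.

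We recall what is known. In the plane, every conductivity is determined, by the theorem of Astala and P\"aiv\"arinta \cite{AP}. For $n\geq3$, uniqueness holds for conductivities that are real-analytic on $\overline\Omega$ \cite{KV}, smooth on $\overline\Omega$ \cite{SU} or Lipschitz \cite{CR}. A recent preprint of Chen, Jiang, Liu and Tao \cite{CJLT} reaches $W^{1,2}(\Omega)$. Metrics that are real-analytic up to the boundary were treated in \cite{LeU,LaU}, and metrics that are smooth up to the boundary in a preprint of OpenAI \cite{O1}.

The known counterexamples are of three kinds. First, the coefficients may degenerate along an interface, as in the cloaks of \cite{GLU}; see \cite{ALP} for the planar case. For warped products, \cite{DKN1} shows that degeneracy is indispensable: a region can be hidden only if the conductivity or its inverse fails to be integrable. Second, one may change the measurements. There are counterexamples with partial data for H\"older metrics \cite{DKN2}, and at non-zero frequency \cite{DEHKN}. Third, for full data at zero frequency, OpenAI \cite{O2} recently gave two distinct conductivities on a ball in $\R^3$ with the same DN map. This was extended in \cite{CJLT} to all $n\geq3$ and to $W^{s,p}$ with $sp<1/2$. These last examples equal $1$ near the boundary and are rough in the interior.

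We show that neither degeneracy nor interior roughness is needed.

\begin{thm}\label{Main}
Let $n\geq3$, let $\Omega\subset\R^n$ be a bounded domain with smooth connected boundary, and let $X\subset\Omega$ be compact. There are an operator $\Lambda$ and a constant $C$ with the following property. For every continuous $\gamma_0:X\to(0,\infty)$ and every $\varepsilon>0$, there is a \emph{real-analytic} function $\gamma$ on $\Omega$ such that
$$
C^{-1}\min(1,\min\gamma_0)\leq\gamma\leq C\max(1,\max\gamma_0),\qquad \sup_X|\gamma-\gamma_0|<\varepsilon,\qquad \Lambda_\gamma=\Lambda .
$$
\end{thm}

The same operator also arises from every possible topology.

\begin{thm}\label{Main2}
With $\Omega$ and $\Lambda$ as above, let $\mathcal M$ be any compact connected smooth $n$-manifold whose boundary is identified with $\partial\Omega$ by a diffeomorphism. Then $\mathcal M$ carries a uniformly elliptic metric $g$, smooth in the interior, with $\Lambda_g=\Lambda$.
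\end{thm}

So the theorems of \cite{KV,SU,O1} become false if regularity up to the boundary is replaced by interior regularity and uniform ellipticity. In Theorem \ref{Main} all solutions are real-analytic in $\Omega$, and unique continuation holds there in its strongest form. Extending $\gamma$ by $1$ to a larger domain gives examples that are real-analytic off a single interface. In contrast with \cite{DKN1,GLU}, nothing degenerates on this interface. The restriction $n\geq3$ is necessary by \cite{AP}. We do not obtain continuity up to the boundary, and we do not claim that $\Lambda$ is the DN map of a constant conductivity.

The proof has three stages. We first show that finitely many Cauchy data on the boundary of a cube, subject to a positivity condition, are realized exactly by one conductivity. Next we glue such cubes into thin \emph{walls}, whose contrast depends only on $n$ and which transmit only a finite-dimensional space of solutions. Finally we take a sequence of walls accumulating at $\partial\Omega$ and smooth them one after another, from the inside out. Smoothing a wall changes the DN map. Seen through the next wall, however, the change has finitely many components, and a small polynomial correction cancels it exactly. In the limit every wall has been smoothed and the DN map has not moved.

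Several tools are borrowed. Thin conducting tubes are a classical way to imitate a network in dimension three; see \cite{CS}. The language of Section \ref{2} comes from the statics of frameworks \cite{RW}. The decay estimate in Section \ref{31} uses Agmon's method \cite{Ag} on functions with vanishing local averages, as in numerical homogenization \cite{MP}. The passage to an analytic limit follows Whitney \cite{Wh}.

Section \ref{2} contains the linear algebra of networks. Section \ref{3} carries out the first two stages, and Section \ref{4} proves the two theorems.

\section{Networks with vector-valued potentials}\label{2}

Consider a countable set of nodes $i$ with bounded \emph{values} $U_i\in\R^m$. Each pair $e=\{i,j\}$ is given an orientation, and we write $dU_e=U_j-U_i$, and similarly $d\zeta_e$ for a scalar sequence $\zeta$.

A \emph{load} is a summable family of \emph{forces} $F_i\in\R^m$, viewed as the functional $F(\zeta)=\sum F_i\zeta_i$. It is \emph{balanced} if $\sum F_i=0$ and the matrix $\sum F_i\otimes U_i$ is symmetric. A \emph{stress} is a family of real numbers $s_e$. It \emph{generates} the functional $\sum_e s_e\,dU_e\,d\zeta_e$, whose force at $i$ is $\sum_js_{ij}(U_i-U_j)$. A finitely supported stress generates a balanced load.

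\begin{lemma}\label{clique}
Let $\cT$ be a set of $N$ nodes whose values affinely span $\R^m$. For $l\in\cT$, let $V_l$ be $U_l$ minus the mean of $U$ over $\cT$, and put $A=N^{-1}\sum V_lV_l^T$.
\begin{enumerate}
\item For any node $i$ and any $F\in\R^m$, the numbers $s_{il}=-N^{-1}F\cdot A^{-1}V_l$ satisfy $\sum_{l\in\cT}s_{il}(U_i-U_l)=F$.
\item A balanced load $F$ supported in $\cT$ is generated by the stress
$$
s_{ll'}=-N^{-1}\big(F_l\cdot A^{-1}V_{l'}+F_{l'}\cdot A^{-1}V_l-V_l\cdot A^{-1}BA^{-1}V_{l'}\big),\qquad B=N^{-1}\sum V_lF_l^T .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $\sum_ls_{il}=0$ and $-\sum_ls_{il}V_l=F$. In (2), $B$ is symmetric because $F$ is balanced, so $s$ is symmetric. Moreover $\sum_{l'}s_{ll'}=0$ and
$-\sum_{l'}s_{ll'}V_{l'}=F_l+BA^{-1}V_l-BA^{-1}V_l=F_l$.
\end{proof}

Subtracting the load generated by the stress in (1) \emph{transfers} a force from $i$ to $\cT$.

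Now suppose that some pairs are declared to be \emph{edges}. Suppose also that each node $i$ has a \emph{frame} $\F_i$, that is, a set of $m+1$ nodes with affinely independent values. Let $A_i$ be the matrix $A$ of $\F_i$ and set $|F|_i^2=F\cdot A_i^{-1}F$. Two nodes $i,j$, possibly equal, are \emph{$C$-linked} if every pair $e$ of distinct nodes in $\{i,j\}\cup\F_i\cup\F_j$ is an edge and satisfies $|dU_e|_i,|dU_e|_j\leq C$. We call these pairs the edges of the link.

\begin{lemma}\label{chain}
Let $F$ be a finitely supported balanced load. Suppose that each node of its support is joined to $i$ by a chain of at least one and at most $r$ $C$-links. Then $F$ is generated by a stress carried by the edges of these links, with
$$
\sum_e|s_e|\leq C_1^{\,r}\sum_l|F_l|_i,\qquad C_1=C_1(m,C).
$$
\end{lemma}

\begin{proof}
A unit vector for $|\cdot|_j$ is a combination, with bounded coefficients, of differences of values on $\F_j$. Hence the norms of linked nodes are uniformly equivalent. Transfer each force $F_l$ to $\F_l$, and then from frame to frame along its chain. The vectors $V_{l'}$ of the frame $\F_j$ satisfy $|V_{l'}|_j^2=m$. So at each transfer, both the stress and the new forces are bounded by a constant times the old forces. We end with a balanced load on $\F_i$, to which Lemma \ref{clique}(2) applies.
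\end{proof}

\section{Prescribed Cauchy data and walls of finite rank}\label{3}

Let $n\geq3$ and $Q=(0,1)^n$. A pair of maps $f,g:\partial Q\to\R^m$ is \emph{admissible} if it has the following properties.
\begin{itemize}
\item[(A1)] The map $g$ is Lipschitz. The map $f$ is the restriction of a smooth map on $\overline Q$ which, for each $a$, is independent of $x_a$ near the faces $x_a=0$ and $x_a=1$.
\item[(A2)] There is a bounded symmetric kernel $k\geq0$ on $\partial Q\times\partial Q$ such that
$$
g(x)=\int_{\partial Q}k(x,y)\,(f(x)-f(y))\,dS(y).
$$
\item[(A3)] There is an open set $T\subset\partial Q$ such that $f(T)$ affinely spans $\R^m$ and $k$ has a positive lower bound on $\partial Q\times T$.
\end{itemize}

\begin{thm}\label{Ext}
If $(f,g)$ is admissible, there are a conductivity $\gamma$ on $Q$ and a map $v\in H^1(Q;\R^m)$ such that $v=f$ on $\partial Q$ and
$$
\int_Q\gamma\,\nabla v\cdot\nabla\zeta\,dx=\int_{\partial Q}g\,\zeta\,dS\qquad\text{for all }\zeta\in H^1(Q).
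$$
\end{thm}

Let $t(x)=\dist(x,\partial Q)$, which is concave, and let $d$ be the length distance of $|dx|/t(x)$. Both $|\log(t(x)/t(y))|$ and $\log(1+|x-y|/t(x))$ are at most $d(x,y)$.

Consider nodes with positions $x_i\in Q$ and values $U_i$, and edges with conductances $c_e>0$. Put $t_i=t(x_i)$, and $t_e=\min(t_i,t_j)$ for $e=\{i,j\}$. We call this network \emph{adapted} to $(f,g)$ if the following hold for some constant $C$.
\begin{itemize}
\item[(N1)] Every $d$-ball of radius $1$ contains at most $C$ nodes, and every $d$-ball of radius $C$ contains a node.
\item[(N2)] Every edge $e=\{i,j\}$ satisfies $d(x_i,x_j)\leq C$ and $C^{-1}\leq c_e/t_e^{n-2}\leq C$.
\item[(N3)] The nodes have frames such that any $i,j$ are joined by a non-empty chain of at most $C(1+d(x_i,x_j))$ $C$-links.
\item[(N4)] We have $U_i=f(x_i)+O(t_i)$. Whenever $\zeta$ is Lipschitz on $\overline Q$ and $\zeta_i=\zeta(x_i)+O(t_i)$,
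$$
\sum_ec_e\,dU_e\,d\zeta_e=\int_{\partial Q}g\,\zeta\,dS .
$$
\end{itemize}
By (N1), $\sum t_i^n<\infty$, so this series converges absolutely. Also, a $d$-ball of radius $r$ contains at most $e^{C(1+r)}$ nodes. Theorem \ref{Ext} follows from Propositions \ref{realize} and \ref{network} below.

\subsection{From a network to a conductivity.}\label{31}

\begin{prop}\label{realize}
If there is a network adapted to $(f,g)$, the conclusion of Theorem \ref{Ext} holds.
\end{prop}

We build the network out of balls and tubes in a poorly conducting background. At finite contrast some current leaks. The leaks decay at an exponential rate that we can choose, so Lemma \ref{chain} allows us to cancel them by retuning the tubes.

\begin{proof}
\emph{Step 1: balls and tubes.} Move the points one at a time, each by at most $t_i/10$. Put $x_i$ at distance at least $\delta_0t_i$ from the affine hull of any three or fewer earlier points within a large fixed $d$-distance. There are boundedly many such hulls, all of dimension at most $2<n$, so this is possible with a fixed $\delta_0>0$. Afterwards any four or fewer nearby points span a uniformly non-degenerate simplex. Thus segments of disjoint edges are uniformly separated at the scale $t$, segments stay away from other nodes, and angles between edges are bounded below. Properties (N1)--(N4) persist. By concavity, $t$ is comparable to $t_e$ along the segment of $e$.

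Fix a small $\delta>0$ and let $B_i=B(x_i,\delta t_i)$. For an edge $e=\{i,j\}$, take the cylinder of radius $\delta^2t_e$ with axis $[x_i,x_j]$. The two cross-sections tangent to $B_i$ and $B_j$ cut it into a \emph{tube} $T_e$ and two \emph{stubs}. Let $N_i$ be the union of $B_i$ and the stubs at $x_i$, and put $N=\bigcup N_i$.

For small $\delta$, we have $N_i\subset B(x_i,2\delta t_i)$ and the balls $B(x_i,3\delta t_i)$ are disjoint. Moreover, each tube is uniformly separated from the other tubes, from the stubs of other edges, and from the sets $N_l$ with $l\notin e$. For a large fixed $C$, the convex sets
$$
Y_i=\{x\in Q:\ |x-x_i|<Ct_i,\ t(x)>t_i/C\}
$$
cover $Q$ with bounded overlap and carry a partition of unity $\vartheta_i$ with $|\nabla\vartheta_i|\leq C/t_i$. We may assume that $Y_i$ contains $N_i$ and its tubes with room to spare.

\medskip
\emph{Step 2: the conductivity.} Let $\alpha$ and $M$ be large parameters. From now on, $C$ is independent of both, and $C_\alpha$ is independent of $M$.

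Let $\theta\in(-1,1)$ be the affine axial coordinate on $T_e$. Let $\psi_e(\theta)$ increase from $0$ to $1$ with derivative proportional to $e^{-\alpha|\theta|}$. Let $a_e$ be the multiple of $e^{\alpha|\theta|}1_{T_e}$ for which $\int a_e|\nabla\psi_e|^2=1$. The field $a_e\nabla\psi_e$ is constant on $T_e$. Hence $\int a_e\nabla\psi_e\cdot\nabla w$ is the difference of the means of $w$ over the two end discs.

For $y$ in the compact convex set $\mathcal Y=\prod_e[-c_e/2,c_e/2]$, define
$$
\gamma=M1_N+\sum_e(c_e+y_e)a_e+M^{-1}b,\qquad b=\sum_ie^{-\alpha|x-x_i|/t_i}1_{Y_i}.
$$
Since $a_e\leq C_\alpha t_e^{2-n}$, this is a conductivity, with bounds independent of $y$. Write $E(u,w)=\int\gamma\nabla u\cdot\nabla w$. Let $W$ be the space of $w\in H^1_0(Q)$ with mean zero on every $N_i$. We claim that
\begin{equation}\label{Hardy}
\int_Q(\gamma-M1_N)\frac{w^2}{t^2}\leq\Big(\frac{C}{\alpha^2}+\frac{C_\alpha}{M}\Big)E(w,w),\qquad w\in W .
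\end{equation}
If $p>0$ satisfies $p'\leq-\alpha p/2$ on $[r_0,r_1]$, integration by parts gives
$$
\int_{r_0}^{r_1}p\,w^2\leq\frac{16}{\alpha^2}\int_{r_0}^{r_1}p\,|w'|^2+\frac4\alpha\,p(r_0)w(r_0)^2 .
$$
Apply this along the axial lines of each half tube, starting from the end disc. Apply it also along the rays of $Y_i$ starting from $\partial B_i$, with $p=r^{n-1}e^{-\alpha r}$ and $r=|x-x_i|/t_i\geq\delta$. By the trace and Poincar\'e inequalities, the boundary terms and the integrals over the balls $B_i$ add up to at most $C_\alpha\int_N|\nabla w|^2\leq C_\alpha M^{-1}E(w,w)$. This proves (\ref{Hardy}).

\medskip
\emph{Step 3: the leaks.} Define $\tilde\varphi_i$ to be $1$ on $N_i$, to be the matching function $\psi_e$ or $1-\psi_e$ on the tubes at $i$, and to vanish on the other tubes and sets $N_l$. By Step 1, it extends to a function supported in $Y_i$ with Lipschitz constant $C_\alpha/t_i$. The functions $\varphi_i=\tilde\varphi_i+\vartheta_i(1-\sum_l\tilde\varphi_l)$ have the same values on $N$ and on the tubes, and their sum is $1$.

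For a sequence $\zeta$, put $\zeta^0=\sum\zeta_i\varphi_i$. Nearby nodes are joined by boundedly many edges, so we can write
$$
\nabla\zeta^0=\sum_ed\zeta_e\,\xi_e .
$$
Here $|\xi_e|\leq C_\alpha/t_e$, and $\xi_e$ is supported in a $d$-ball $O_e$ of radius $C$ about $e$. Also $\xi_e=\nabla\psi_e$ on $T_e$, and $\xi_e=0$ on $N$ and on the other tubes. We take $O_e$ to contain $N_i$ for $i\in e$. For $w\in W$,
\begin{equation}\label{residual}
\Big|\int\gamma\,\xi_e\cdot\nabla w\Big|\leq C_\alpha M^{-1/2}\,t_e^{(n-2)/2}\Big(\int_{O_e}\gamma|\nabla w|^2\Big)^{1/2}.
\end{equation}
Indeed, the tube contributes $c_e+y_e$ times a difference of means over end discs, and each mean is at most $Ct_e^{1-n/2}\|\nabla w\|_{L^2(N_i)}$. The contribution of $M^{-1}b$ is bounded by the Cauchy--Schwarz inequality.

Let $w_e\in W$ satisfy $E(w_e,w)=\int\gamma\,\xi_e\cdot\nabla w$ for all $w\in W$, and set
$$
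v=U^0-\sum_edU_e\,w_e .
$$
The series converges in $W$ because $\sum dU_e\,\xi_e$ converges in $L^2$. The map $v$ is $E$-orthogonal to $W$, and it has trace $f$ by (N4).

Let $\zeta$ be Lipschitz on $\overline Q$ and let $\zeta_i$ be its mean on $N_i$. Then $\zeta-\zeta^0\in W$, and therefore
\begin{equation}\label{effective}
E(v,\zeta)=E(v,\zeta^0)=\sum_e(c_e+y_e)\,dU_e\,d\zeta_e+\sum_{e,e'}R_{ee'}\,dU_e\,d\zeta_{e'} ,
\end{equation}
where $R_{ee'}=M^{-1}\int b\,\xi_e\cdot\xi_{e'}-E(w_e,w_{e'})$ is symmetric. We claim that for any given $\lambda$, if $\alpha$ and then $M$ are large enough,
\begin{equation}\label{decay}
|R_{ee'}|\leq C_\alpha M^{-1}(t_et_{e'})^{(n-2)/2}\exp(-\lambda\, d(e,e')).
\end{equation}

The first term of $R_{ee'}$ is local and satisfies this bound. For the second, choose $h\geq0$ which vanishes on $O_e$, is constant on each $N_i$, and satisfies $|\nabla h|\leq C/t$ and $|h-d(\cdot,e)|\leq C$. It is obtained by flattening $(d(\cdot,e)-C)_+$ inside the balls $B(x_i,3\delta t_i)$. Put $\rho=\exp(\lambda\min(h,\inf_{O_{e'}}h))$. Multiplication by $\rho$ preserves $W$, and $\rho=1$ on $O_e$. Hence
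$$
E(\rho w_e,\rho w_e)=E(w_e,\rho^2w_e)+\int\gamma|\nabla\rho|^2w_e^2=E(w_e,w_e)+\int\gamma|\nabla\rho|^2w_e^2 .
$$
Since $\nabla\rho=0$ on $N$, (\ref{Hardy}) applied to $\rho w_e$ bounds the last integral by half of the left side, once $\alpha$ and $M$ are large. By (\ref{residual}), the left side is then at most $C_\alpha M^{-1}t_e^{n-2}$. On $O_{e'}$, $\rho$ is a constant which is at least $\exp(\lambda(d(e,e')-C))$. Applying (\ref{residual}) to $e'$ and $w=w_e$ gives (\ref{decay}).

\medskip
\emph{Step 4: tuning.} For two edges $e,e'$ at distance $r$, the load
$$
\zeta\mapsto\tfrac12\big(dU_e\,d\zeta_{e'}+dU_{e'}\,d\zeta_e\big)
$$
is balanced. By (N3) and Lemma \ref{chain}, it is generated by a stress $s^{ee'}$ of size at most $\exp(C(1+r))$, supported within distance $C(1+r)$ of $e$. These stresses do not depend on $\alpha$, $M$ or $y$. Put
$$
S(y)=\sum_{e,e'}R_{ee'}(y)\,s^{ee'} .
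$$
Among the pairs at distance between $r$ and $r+1$, at most $\exp(C(1+r))$ contribute to a given edge $e''$. For these, $t_e$ and $t_{e'}$ are at most $\exp(C(1+r))\,t_{e''}$. We can therefore fix $\lambda$, and then $\alpha$, so that (\ref{decay}) gives
$$
\sum_{e,e'}|R_{ee'}|\,|s^{ee'}_{e''}|\leq C_\alpha M^{-1}c_{e''}.
$$
For large $M$, the map $-S$ sends $\mathcal Y$ into itself. It is continuous for the product topology: if $y$ converges, then $\gamma$ converges boundedly almost everywhere, so each $w_e$ converges in $W$. By the Schauder--Tychonoff theorem, $y+S(y)=0$ for some $y$. All the series converge absolutely, so (\ref{effective}) and (N4) give
$$
E(v,\zeta)=\sum_ec_e\,dU_e\,d\zeta_e=\int_{\partial Q}g\,\zeta\,dS .
$$
This extends to $\zeta\in H^1(Q)$ by density.
\end{proof}

\subsection{Construction of the network.}

\begin{prop}\label{network}
Every admissible pair has an adapted network.
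\end{prop}

\begin{proof}
Let $J$ be a large integer. Until the last paragraph, all constants are independent of $J$.

\medskip
\emph{Step 1: approximate equilibrium.} A \emph{site} of level $j\geq J$ is a pair $q=(j,p)$ with $p\in\partial Q\cap2^{-j}\mathbb Z^n$. Write $t=2^{-j}$ and
$$
\phi_q(x)=\prod_a\big(1-|x_a-p_a|/t\big)_+,\qquad \omega_q=\int_{\partial Q}\phi_q\,dS\asymp t^{n-1}.
$$
The functions $\phi_q$ of one level form a partition of unity on $\partial Q$. The nodes are the pairs $(q,\nu)$ with $0\leq\nu\leq m$. We place them on the segment from $p$ to the centre of $Q$, at distance $t$ from $\partial Q$. Let $z_0,\dots,z_m$ be the vertices of a regular simplex centred at $0\in\R^m$, and put
$$
U_{(q,\nu)}=f(p)-t\,g(p)+t^{3/2}z_\nu .
$$
The last term is too small to affect the Cauchy data, but it dominates the discretization error $t^2$.

Let $\beta=2^{3/2}+2^{-1/2}-3>0$. Define $(m+1)c^0$ as the sum of the following conductances:
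\begin{itemize}
\item $2^{j+1}\int_{\partial Q}\phi_q\phi_{q'}$ between $(q,\nu)$ of level $j$ and $(q',\nu)$ of level $j+1$;
\item $\beta2^j\omega_q/(m+1)$ between two nodes of the same site $q$;
\item $(m+1)^{-1}\iint\phi_q(x)k(x,y)\phi_{q'}(y)$ between distinct nodes $(q,\nu)$, $(q',\nu')$ of level $J$.
\end{itemize}
Edges of the first two kinds are called \emph{short}. Their conductances are comparable to $t^{n-2}$.

Let $F^0_i=\sum_lc^0_{il}(U_i-U_l)$. If $p_a\in\{0,1\}$, then $\partial_af(p)=0$ by (A1). Otherwise $\phi_q\,dS$ is symmetric in $x_a$ about $p_a$. Hence $\int\phi_q(f-f(p))\,dS=O(t^2\omega_q)$. The same holds for the multilinear interpolants of $f$ at levels $j\pm1$. So, up to $O(t^n)$, the contributions to $(m+1)F^0_{(q,\nu)}$ are
$$
\begin{array}{ll}
\omega_q\big(-g(p)+(2-2^{-1/2})t^{1/2}z_\nu\big)&\text{from level }j+1,\\[2pt]
\omega_q\big(g(p)+(1-2^{3/2})t^{1/2}z_\nu\big)&\text{from level }j-1,\text{ if }j>J,\\[2pt]
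\omega_q\,\beta\,t^{1/2}z_\nu&\text{from the same site},\\[2pt]
\omega_q\,g(p)&\text{from the third kind of edge, if }j=J.
\end{array}
$$
The last line uses (A2). Thus $F^0_i=O(t_i^n)$ at levels $j>J$, and $F^0_i=O(t_i^{n-1/2})$ at level $J$. Sum by parts over the levels up to $j$ and let $j\to\infty$. For $\zeta$ as in (N4), the first line gives
\begin{equation}\label{green0}
\sum_ec^0_e\,dU_e\,d\zeta_e=\int_{\partial Q}g\,\zeta\,dS+F^0(\zeta).
\end{equation}

\medskip
\emph{Step 2: more edges.} Put $\mu_i=2\sum_lc^0_{il}\asymp t_i^{n-2}$. Consider the reversible Markov chain with $P_{ii}=1/2$ and $P_{il}=c^0_{il}/\mu_i$, and define
$$
c_{il}=\tfrac13\mu_i(P^3)_{il},\qquad F_i=\sum_lc_{il}(U_i-U_l).
$$
Then $F/\mu=\frac13(1+P+P^2)(F^0/\mu)$. So $F_i=O(t_i^n)$ at levels $j\geq J+3$, and $F_i=O(t_i^{n-1/2})$ at the first three levels. We claim that
\begin{equation}\label{green}
\sum_ec_e\,dU_e\,d\zeta_e=\int_{\partial Q}g\,\zeta\,dS+F(\zeta).
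\end{equation}

The left side equals
$$
\tfrac16\sum\mu_{i_0}P_{i_0i_1}P_{i_1i_2}P_{i_2i_3}\,(U_{i_3}-U_{i_0})(\zeta_{i_3}-\zeta_{i_0}).
$$
Expand both differences into three increments. The three diagonal terms give the left side of (\ref{green0}). If the increment of $U$ comes after that of $\zeta$, summing over its endpoint replaces it by $-F^0/\mu$. Since $\sum|F^0_i|<\infty$, such a term is a summable load applied to $\zeta$. The remaining terms are the same after reversing the path. So (\ref{green}) holds with some summable load, and finitely supported $\zeta$ identify this load with $F$.

By (A2), $\int g=0$ and $\int g\otimes f$ is symmetric. Taking $\zeta=1$ and the components of $U$ in (\ref{green}) shows that $F$ is balanced.

\medskip
\emph{Step 3: frames.} For a node $i$ at the site $(j,p)$, let
$$
\mathcal K_i=\{t\,Df(p)\xi+t\,r\,g(p)+t^{3/2}z:\ |\xi|,|r|,|z|\leq1\}\subset\R^m .
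$$
By Taylor's formula, $U_l-U_i\in C_R\mathcal K_i$ whenever the site $(j',p')$ of $l$ satisfies $|p'-p|+2^{-j'}\leq Rt$.

Conversely, every element of $\mathcal K_i$ is a combination, with bounded coefficients, of differences along the short edges at $i$. Indeed, the nodes of the same site give $t^{3/2}z$. The site $(j+1,p)$ then gives $t\,g(p)$. Moving this site by $t/2$ in the direction $a$, for $p_a\notin\{0,1\}$, then gives $t\,\partial_af(p)$.

Among $i$ and its short neighbours, choose $\F_i$ so that its values span a simplex of maximal volume. The values of all these nodes then have barycentric coordinates in $[-1,1]$. It follows that $|\cdot|_i\leq C$ on $\mathcal K_i$, and in particular
\begin{equation}\label{norm}
|z|_i\leq Ct_i^{-3/2}|z|,\qquad z\in\R^m .
\end{equation}
Distinct nodes joined by at most three short edges have $c_{il}\asymp t_i^{n-2}$. Hence each node is $C$-linked with itself and with its short neighbours.

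\medskip
\emph{Step 4: exact equilibrium.} Let $F'$ be the part of $F$ at levels $j\geq J+3$. Give each node of level $j>J$ a parent among its short neighbours of level $j-1$. Write $l\preceq i$ if $l$ is $i$ or a descendant of $i$. Then $\sum_{l\preceq i}|F'_l|\leq Ct_i^n$, and the values $U_l$, $l\preceq i$, have bounded barycentric coordinates with respect to $\F_i$.

Distribute each $F'_l$, $l\preceq i$, over $\F_i$ according to these coordinates, and call the resulting load $G^i$. This operation preserves both the total force and the matrix $\sum F'_l\otimes U_l$. Hence
$$
F'_i\delta_i+\sum_{l\text{ child of }i}G^l-G^i
$$
is balanced, and it is supported within two short edges of $i$. By Lemma \ref{chain} and (\ref{norm}), it is generated by a local stress of size $O(t_i^{n-3/2})$. Sum these stresses over $i$. The loads telescope, since those $G^l$ with $l$ of level $j$ have total size $O(2^{-j})$. We obtain a stress $s'$ with $|s'_e|\leq Ct_e^{1/2}c_e$ which generates $F'-\sum_{i\text{ of level }J}G^i$.

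What remains of $F$ is a balanced load on the first three levels, with forces $O(t^{n-1/2})$, where now $t=2^{-J}$. These levels have $O(t^{1-n})$ nodes. Let $\cT$ be the set of nodes of level $J$ for which the support of $\phi_q$ on $\partial Q$ lies in $T$. By (A3), for large $J$, we have $\#\cT\asymp t^{1-n}$, and the matrix $A$ of $\cT$ has bounded inverse. Also $c_{il}\geq t^{2n-2}/C$ for $l\in\cT$ and $i\ne l$ in the first three levels, because the chain can reach level $J$ in two steps and then jump to $l$.

Transfer the remaining load to $\cT$ by Lemma \ref{clique}(1). The forces stay $O(t^{n-1/2})$. Then apply Lemma \ref{clique}(2). The total stress $s''$ of these two operations is $O(t^{2n-3/2})$, so $|s''_e|\leq Ct^{1/2}c_e$.

Now fix $J$ so large that $|s'_e|+|s''_e|\leq c_e/2$. By (\ref{green}), the conductances $c-s'-s''$ satisfy (N4). Properties (N1) and (N2) hold, since only finitely many edges involve the kernel $k$. For (N3), follow the parents of $i$ and $l$ until their scale is comparable to $|x_i-x_l|+\min(t_i,t_l)$, or until level $J$. This takes at most $C(1+d(x_i,x_l))$ steps, and the two ancestors are joined by boundedly many short edges.
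\end{proof}

\subsection{Walls of finite rank.}

\begin{thm}\label{Wall}
Let $n\geq3$. On every smooth bounded domain $D\subset\R^n$ there is a conductivity $\gamma_D$, with bounds depending only on $n$, with the following property. For each $K\Subset D$, the restrictions to $K$ of the solutions $u\in H^1(D)$ of $\operatorname{div}(\gamma_D\nabla u)=0$ form a finite-dimensional space.
\end{thm}

\begin{proof}
Decompose $D$ into closed dyadic Whitney cubes \cite[Ch.~VI]{St}, and let $\ell_w$ be the side of the cube $w$. Cubes that meet have side ratio at most $4$. Write $w\sim w'$ if two cubes share an $(n-1)$-dimensional piece of a face. Let $\cN_w$ be the set of cubes meeting $w$. It has at most $L=L(n)$ elements, and it is connected for $\sim$ because it covers a neighbourhood of $w$.

Put $c_{ww'}=\min(\ell_w,\ell_{w'})^{n-2}$. A function $(e_w)$ on the cubes is \emph{harmonic} if the currents $J_{ww'}=c_{ww'}(e_{w'}-e_w)$ satisfy $\sum_{w'\sim w}J_{ww'}=0$ for every $w$. We shall turn each harmonic function into a solution by a local linear rule.

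\medskip
\emph{Step 1: a finite network in each cube.} For every $w$ and every $Q\in\cN_w$, place in $Q$ a node $(Q,w)$ with potential $e_w$. Let $\eta=1/(2L)$. If $w\sim w'$ and $Q\in\cN_w\cap\cN_{w'}$, join $(Q,w)$ to $(Q,w')$ with conductance $\eta c_{ww'}$.

For each pair $w\sim w'$, choose one of the two cubes as its \emph{root}. For each of the two orderings $(w,w')$, do the following. Choose a spanning tree of $\cN_w$ with this root. In each $Q\in\cN_w$ place a node $(Q,w,w')$ with potential
$$
e_w+\frac{L-\operatorname{depth}(Q)}{2L}\,(e_{w'}-e_w).
$$
Put $r_Q=1/\#\cN_w-\eta1_{Q\in\cN_{w'}}>0$. Join $(Q,w,w')$ to $(Q,w)$ by a wire which brings the current $r_QJ_{ww'}$ to $(Q,w)$. If $Q$ has a parent $Q'$, join $(Q',w,w')$ to $(Q,w,w')$ by a wire which brings the current $\sum_{Q''\preceq Q}r_{Q''}J_{ww'}$ to the latter. These requirements define positive conductances that do not depend on $e$.

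In the root cube, the nodes of the two orderings have the same potential, and we identify them. Kirchhoff's law holds at this node because $\sum_Qr_Q=1-\eta\#(\cN_w\cap\cN_{w'})$ is symmetric in $w,w'$. It holds at the other nodes $(Q,w,w')$ by construction. It holds at $(Q,w)$ because this node receives $J_{ww'}/\#\cN_w$ from each $w'$.

Cut each wire between a cube and its parent at the midpoint. This creates a \emph{terminal} $\tau$ shared by the two cubes, with potential $p_\tau$. Let $w(\tau)$ be the first cube of the ordered pair concerned, and let $I_{Q,\tau}$ be the current entering $Q$ at $\tau$. The two cubes have opposite currents, and
\begin{equation}\label{parallel}
I_{Q,\tau}=\lambda_{Q,\tau}\,(p_\tau-e_{w(\tau)}),
\end{equation}
with $\lambda_{Q,\tau}>0$ in the child cube. In the parent cube, $p_\tau$ lies between the potentials of two nodes.

The nodes in $Q$ form a connected network, since $\cN_Q$ is connected, and the terminals are attached to it as leaves. By the strong maximum principle, every node potential is a convex combination of the $p_\tau$ with strictly positive weights. Eliminating the nodes gives
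\begin{equation}\label{schur}
I_{Q,\tau}=\sum_{\tau'}b_{\tau\tau'}(p_\tau-p_{\tau'}),\qquad b_{\tau\tau'}=b_{\tau'\tau}>0 .
\end{equation}

Let $\mathcal H_Q$ be the space of functions on $\cN_Q$ and its $\sim$-neighbours which are harmonic on $\cN_Q$. We regard all potentials and currents in $Q$ as vectors in the dual of $\mathcal H_Q$, and identify the affine hull of the $p_\tau$ with $\R^m$. The node potentials then lie in the interior of the convex hull $\mathcal P$ of the $p_\tau$. (If $m=0$, any conductivity on $Q$ will serve below.)

\medskip
\emph{Step 2: Cauchy data.} Take a smooth function $\vartheta\geq0$ on $\R$ which equals $1$ on $[-\frac{17}{32},\frac{17}{32}]$ and vanishes outside $[-\frac9{16},\frac9{16}]$. Centre and scale its $n$-fold tensor product on each cube, and normalize to get a partition of unity $\varphi_w$. Put $f_0=\sum\varphi_we_w$. On $Q$ this involves only the cubes $w\in\cN_Q$. It satisfies (A1), because the faces of $Q$ have coordinates in $\frac14\ell_w\mathbb Z$.

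For the terminals between two cubes, choose disjoint discs in the interior of the common face. In the disc of $\tau$, take smooth cutoffs $\chi_\tau,\chi'_\tau$ with values in $[0,1]$ and a smooth probability density $\rho_\tau$. We require $\chi_\tau=1$ on the support of $\chi'_\tau$, and $\chi'_\tau=1$ on the support of $\rho_\tau$. For a small $\kappa>0$, define on $\partial Q$
\begin{align*}
f&=f_0+\sum_\tau\chi_\tau(e_{w(\tau)}-f_0)+\sum_\tau\chi'_\tau(p_\tau-e_{w(\tau)}),\\
g&=(1-\kappa)\sum_\tau\rho_\tau I_{Q,\tau}+\kappa g_1,\qquad g_1=\sum_\tau\frac{\chi'_\tau}{\int\chi'_\tau}\,I_{Q,\tau}.
\end{align*}
On a common face, two cubes have the same $f$ and opposite $g$. We choose the discs and cutoffs from a finite list, up to scaling. There are then finitely many types of cubes up to translation and dilation, and the list of types depends only on $n$.

We show that $(f,g)$ is admissible for small $\kappa$. First, there are bounded measurable functions $a_\tau\geq c>0$ such that
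\begin{equation}\label{cone}
g_1(x)=\sum_\tau a_\tau(x)\,(f(x)-p_\tau).
\end{equation}
Suppose that $Q$ is the child cube of a terminal $\tau_0$ and that $\chi'_{\tau_0}(x)\geq1/2$. By (\ref{parallel}), $g_1(x)$ is a fixed positive multiple of $f(x)-e_{w(\tau_0)}$, and we write $e_{w(\tau_0)}$ as a convex combination with positive weights. At all other points, $f(x)$ stays in a compact subset of the interior of $\mathcal P$. There we write $f=\sum\theta_\tau p_\tau$ with $\theta_\tau\geq c$ and $\sum\theta_\tau=1$. We also write $g_1=-\sum\theta'_\tau p_\tau$ with bounded $\theta'_\tau$ of sum zero, and take $a_\tau=C\theta_\tau+\theta'_\tau$ with $C$ large.

Let $k_1(x,y)=\sum_\tau\big(a_\tau(x)\rho_\tau(y)+a_\tau(y)\rho_\tau(x)\big)$. Since $f=p_\tau$ on the support of $\rho_\tau$, (\ref{cone}) gives
$$
\int k_1(x,y)(f(x)-f(y))\,dS(y)=g_1(x)+\sum_\tau\rho_\tau(x)R_\tau
$$
for some vectors $R_\tau$. The left side has integral zero and a symmetric moment against $f$. The same is true of $g_1$, by (\ref{parallel}) and (\ref{schur}). So $(R_\tau)$ is a balanced load on the points $p_\tau$. By Lemma \ref{clique}(2), it is generated by a stress $s$. For small $\kappa$, the kernel
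$$
k=\kappa k_1+\sum_{\tau\neq\tau'}\big((1-\kappa)b_{\tau\tau'}-\kappa s_{\tau\tau'}\big)\,\rho_\tau\otimes\rho_{\tau'}
$$
satisfies (A2), and it satisfies (A3) with $T=\{\sum\rho_\tau>c\}$ for small $c$. One value of $\kappa$ serves for all types.

\medskip
\emph{Step 3: gluing.} Apply Theorem \ref{Ext} to each type, and let $\gamma_D$ be the resulting conductivity. Given a harmonic function $e$, evaluate the map $v$ of each cube at $e$. Traces agree and fluxes cancel, so we obtain a solution $u_e\in H^1_{loc}(D)$. Its restriction to $K$ depends linearly on finitely many values $e_w$.

Let $\mathcal E(e)=\sum c_{ww'}(e_w-e_{w'})^2$ and $u^0_e=\sum\varphi_we_w$. Both $e\mapsto u_e$ and $e\mapsto u^0_e$ are local and reproduce constants. As there are finitely many types,
\begin{equation}\label{energy}
\int_D\Big(|\nabla u_e|^2+|\nabla u^0_e|^2+\frac{|u_e-u^0_e|^2}{\dist(x,\partial D)^2}\Big)\leq C\,\mathcal E(e).
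\end{equation}
The bound on $\nabla u^0_e$ also holds when $e$ is not harmonic.

Let $\zeta\in C^\infty(\overline D)$, and let $\zeta_w$ be its value at the centre of $w$. Minimize $\mathcal E$ over $(\zeta_w)$ plus the $\mathcal E$-completion of the finitely supported functions. By (\ref{energy}) and the Poincar\'e inequality, this completion consists of functions, and $e\mapsto u^0_e$ maps it into $H^1_0(D)$. The minimizer $e$ is harmonic. The function $\sum\varphi_w\zeta_w-\zeta$ is Lipschitz and vanishes on $\partial D$, so $u^0_e-\zeta\in H^1_0(D)$. By (\ref{energy}), $u_e-u^0_e\in H^1_0(D)$ as well.

Thus every solution with smooth boundary data is some $u_e$. These solutions are dense among all $H^1$ solutions, and finite-dimensional spaces are closed. This proves the theorem.
\end{proof}

\section{Invisibility for real-analytic conductivities}\label{4}

\subsection{The reference medium.}

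Write $\Omega_s=\{x\in\Omega:\dist(x,\partial\Omega)>s\}$. Choose small numbers $s_{-1}>s_0>s_1>\cdots$ tending to $0$, such that $X\subset H:=\Omega_{s_{-1}}$. Put
$$
D_j=\Omega_{s_{2j}}\ \ (j\geq0),\qquad K_j=\Omega_{s_{2j-1}},\quad G_j=K_j\setminus\overline{D_{j-1}}\ \ (j\geq1).
$$
These are smooth domains, and they are connected because $\partial\Omega$ is.

We define a reference medium $\gamma_*$. In $D_0$ it is a perfect conductor, which means that the competitors in (\ref{DN}) are constant there. On the \emph{wall} $D_j\setminus K_j$ it equals the conductivity $\gamma_{D_j}$ of Theorem \ref{Wall}. On the \emph{gaps} $G_j$ it will be chosen in Lemma \ref{control}.

Let $Z_j\subset H^{1/2}(\partial D_j)$ be the space of data whose $\gamma_{D_j}$-solution is constant on $K_j$. By Theorem \ref{Wall}, it has a finite-dimensional complement $\mathcal V_j$. A solution that is constant on $K_j$ remains a solution whatever medium fills $K_j$. So on $Z_j$, the DN map of $D_j$ does not depend on the filling.

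Let $\mathcal S_j$ be the space of quadratic forms on $\mathcal V_j$. For a filling $\gamma$ of $K_j$, let $\Phi_j(\gamma)\in\mathcal S_j$ be the restriction to $\mathcal V_j$ of the DN form of $D_j$. We conclude that
\begin{equation}\label{finite}
\Phi_j(\gamma)\ \text{determines the whole DN map of }D_j .
\end{equation}
If $u^h$ is the solution with data $h$, the derivative of $\Phi_j$ in the direction $b$ is
\begin{equation}\label{derivative}
\big(d\Phi_j(\gamma)b\big)(h)=\int_{K_j}b\,|\nabla u^h|^2 .
\end{equation}

\begin{lemma}\label{control}
One can choose $\gamma_*$ on the gaps, with values in $[\frac12,2]$, so that $d\Phi_j(\gamma_*)$ maps $L^\infty(G_j)$ onto $\mathcal S_j$ for every $j\geq1$.
\end{lemma}

\begin{proof}
Suppose that $\gamma_*$ has been chosen in $D_{j-1}$. It is enough to find one conductivity $\gamma'$ on $G_j$, of any contrast, for which the derivative is onto. Indeed, a suitable minor of the derivative is then real-analytic and not identically zero along $1+\theta(\gamma'-1)$, $0\leq\theta\leq1$. It is therefore non-zero for arbitrarily small $\theta$.

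Start with conductivity $1$ on $G_j$. Let $E(u)$ be the corresponding energy on $D_j$, and let $N=\dim\mathcal V_j$. Fix a ball $B\Subset G_j$. If $u^h$ is constant on $B$, it is constant on $G_j$ by harmonicity, hence on $K_j$, and so $h\in Z_j$. We can therefore choose $y_0,\dots,y_N\in B$ in general position such that
$$
h\mapsto\big(u^h(y_a)-u^h(y_0)\big)_{1\leq a\leq N}
$$
is an isomorphism from $\mathcal V_j$ to $\R^N$. Let $B_a=B(y_a,r)$ with $r$ small. For $\tau=(\tau_{ab})_{a<b}$ with non-negative entries, put
$$
\Psi(\tau)(h)=\min\Big\{E(u)+\sum_{a<b}\tau_{ab}(u_a-u_b)^2:\ u_{|\partial D_j}=h,\ u\text{ equals a constant }u_a\text{ on each }B_a\Big\}.
$$
Flattening $u^h$ on the balls costs energy $O(r^n)$. So for $\tau=0$ the minimizer is within $O(r^{n/2})$ of $u^h$ in $H^1$, and the Sobolev inequality gives $u_a=u^h(y_a)+O(r)$. Fix $r$ small, and then $\tau^0$ small with positive entries. The map $h\mapsto(u_a-u_0)_a$ is still an isomorphism. Hence the forms $\partial\Psi/\partial\tau_{ab}=(u_a-u_b)^2$ at $\tau^0$ are a basis of $\mathcal S_j$.

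Let $T_{ab}$ be the cylinder of radius $\rho$ with axis $[y_a,y_b]$, let $A_\rho$ be the measure of its cross-section, and put $L_{ab}=|y_a-y_b|-2r$. On $G_j$, set
$$
\gamma_{\rho,\tau}=1+\rho^{-2n}\sum_a1_{B_a}+\sum_{a<b}\tau_{ab}\frac{L_{ab}}{A_\rho}1_{T_{ab}} .
$$
We claim that $\Phi_j(\gamma_{\rho,\tau})(h)\to\Psi(\tau)(h)$ as $\rho\to0$.

For the upper bound, it suffices to consider competitors $u$ for $\Psi$ that are Lipschitz near $\overline B$. Define $\hat u$ to be $u_a$ on $B_a$. Near each segment, let $\hat u$ be the function of the axial coordinate that passes linearly from $u_a$ to $u_b$ along the part of the axis between the balls. Segments have zero capacity when $n\geq3$. So there are cutoffs $0\leq\chi\leq1$, equal to $1$ near the segments, with arbitrarily small support around them and arbitrarily small $H^1$ norm. For small $\rho$, the function $u'=u+\chi(\hat u-u)$ has energy $E(u')+\sum\tau_{ab}(u_a-u_b)^2$, and $E(u')$ is close to $E(u)$.

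For the lower bound, note that the minimizers are bounded in $H^1$ and that their gradients are $O(\rho^n)$ in $L^2(B_a)$. Their weak limits are thus constant on the balls. By the trace inequality, their mean over the last cross-section of $T_{ab}$ inside $B_a$ differs from their mean over $B_a$ by $O(\rho^{n-(n-1)/2})$. The Cauchy--Schwarz inequality along the cylinders and the lower semicontinuity of $E$ now prove the claim.

Both $\Phi_j(\gamma_{\rho,\tau})(h)$ and $\Psi(\tau)(h)$ are differentiable in $\tau$, and they are concave because they are minima of affine functions. Their derivatives therefore converge too. So $\gamma'=\gamma_{\rho,\tau^0}$ has the required property for small $\rho$.
\end{proof}

We let $\Lambda$ be the DN map of $\gamma_*$ on $\Omega$. Outside $D_0$, the bounds of $\gamma_*$ depend only on $n$.

\subsection{Proof of Theorem \ref{Main}.}

We use the following consequence of Brouwer's theorem twice.

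\begin{itemize}
\item[(B)] Let $\Psi$ be a $C^1$ map between spaces of the same finite dimension, with $d\Psi(0)$ invertible. For every small $r>0$ there is $\eta>0$ such that any continuous map within $\eta$ of $\Psi$ on $\{|c|\leq r\}$ takes the value $\Psi(0)$ on this ball.
\end{itemize}

We construct conductivities $\gamma_j$ on $\Omega$, for $j\geq1$, such that
\begin{equation}\label{induction}
\gamma_j=\gamma_*\ \text{ outside }K_j,\qquad \Phi_j(\gamma_j)=\Phi_j(\gamma_*).
\end{equation}
By (\ref{finite}), $\gamma_j$ and $\gamma_*$ then have the same DN map on $D_j$. Consequently $\Lambda_{\gamma_j}=\Lambda$, and their solutions in $D_{j+1}$ with the same boundary data agree on $G_{j+1}$.

\medskip
\emph{Step 1: inserting $\gamma_0$.} Extend $\gamma_0$ continuously to $\overline H$ with the same bounds. By Lemma \ref{control}, choose $b_1,\dots,b_N\in L^\infty(G_1)$ such that $\Psi(c)=\Phi_1(\gamma_*+\sum c_lb_l)$ has an invertible derivative at $0$.

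Replace the perfect conductor by the constant $M$ on $D_0\setminus H$ and by an arbitrary medium in $H$. The resulting form is at most $\Psi(c)$. It is at least the form $\Psi_M(c)$ obtained by omitting the energy in $H$. The shell $D_0\setminus\overline H$ is connected, so $\Psi_M(c)$ increases to $\Psi(c)$ as $M\to\infty$. By Dini's theorem, the convergence is uniform for small $c$.

By (B), there is an $M$, \emph{independent of the medium in $H$}, for which some small $c$ restores the value $\Phi_1(\gamma_*)$. With $\gamma_0$ in $H$, this defines $\gamma_1$. It satisfies the bounds stated in the theorem. We may assume that $\varepsilon<\frac12\inf\gamma_1$ and that $\varepsilon<\frac12$.

\medskip
\emph{Step 2: smoothing the $j$-th wall.} Suppose that $\gamma_j$ satisfies (\ref{induction}). By (\ref{derivative}) and Lemma \ref{control}, $d\Phi_{j+1}(\gamma_j)$ is onto. Polynomials are weak-$*$ dense in $L^\infty(K_{j+1})$. So there are real polynomials $b_1,\dots,b_N$ for which
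$$
\Psi(c)=\Phi_{j+1}\Big(\gamma_j+\sum c_lb_l\Big)
$$
has an invertible derivative at $0$. Note that $\Psi(0)=\Phi_{j+1}(\gamma_*)$.

Extend $\gamma_j$ by $1$ to $\R^n$. For $s>0$, the heat regularization $e^{s\Delta}\gamma_j$ is entire and has the same bounds on $\R^n$. It tends to $\gamma_j$ almost everywhere as $s\to0$. The forms (\ref{DN}) are continuous under almost everywhere convergence with uniform bounds. Hence $\Phi_{j+1}(e^{s\Delta}\gamma_j+\sum c_lb_l)\to\Psi(c)$ uniformly for small $c$. By (B), there are $c(s)\to0$ such that the entire function
$$
P_{j+1}=e^{s\Delta}\gamma_j+\sum c_l(s)\,b_l
$$
satisfies $\Phi_{j+1}(P_{j+1})=\Phi_{j+1}(\gamma_*)$. Define $\gamma_{j+1}=P_{j+1}$ on $K_{j+1}$ and $\gamma_{j+1}=\gamma_*$ elsewhere. Then (\ref{induction}) holds for $j+1$.

It remains to choose $s$. We require that $|\sum c_lb_l|\leq2^{-j-1}\varepsilon$ on $\Omega$, so that the bounds of the $\gamma_j$ deteriorate by less than $\varepsilon$ in total. For $j=1$, we also require $|P_2-\gamma_0|\leq\varepsilon/4$ on $X$. This is possible because $\gamma_1$ is continuous near $X$. For $j\geq2$, we require
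\begin{equation}\label{complex}
|P_{j+1}-P_j|\leq2^{-j-1}\varepsilon\quad\text{on}\quad \mathcal X_j=\big\{x+iy:\ x\in\overline{D_{j-1}},\ |y|\leq\tfrac12\dist(x,\partial K_j)\big\}.
\end{equation}
To see that this is possible, recall that $P_j$ is a heat regularization plus a polynomial. Hence $e^{s\Delta}P_j\to P_j$ locally uniformly in $\mathbb C^n$. The difference $\gamma_j-P_j$ vanishes on $K_j$ and has polynomial growth on $\R^n$. Therefore
$$
\big|e^{s\Delta}(\gamma_j-P_j)(x+iy)\big|\leq(4\pi s)^{-n/2}\int_{\R^n\setminus K_j}e^{(|y|^2-|x-z|^2)/4s}\,|\gamma_j-P_j|(z)\,dz,
$$
and this tends to $0$ uniformly on $\mathcal X_j$.

\medskip
\emph{Step 3: the limit.} Every point of $\Omega$ has a complex neighbourhood that is contained in $\mathcal X_j$ for all large $j$. By (\ref{complex}), the $\gamma_j$ converge locally uniformly to a real-analytic function $\gamma$ on $\Omega$, and $|\gamma-\gamma_0|<\varepsilon$ on $X$. The $\gamma_j$ and $\gamma$ satisfy the bounds of the theorem, with a constant depending only on $n$ and $M$. Passing to the limit in (\ref{DN}) gives $\Lambda_\gamma=\Lambda$. \qed

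\subsection{Proof of Theorem \ref{Main2}.}

Use a collar of $\partial\mathcal M$ to write $\mathcal M=(\overline\Omega\setminus H)\cup\mathcal M'$, where $\mathcal M'$ is a compact manifold with boundary $\partial H$. Give $\mathcal M'$ any smooth metric which continues $M^{2/(n-2)}dx^2$ smoothly across $\partial H$. Step 1 above applies to an arbitrary medium in place of $H$, so it gives (\ref{induction}) for $j=1$.

Choose a smooth cutoff $0\leq\chi\leq1$ which vanishes near $\overline H$ and equals $1$ outside a compact subset of $D_0$. Extend $\gamma_j$ by $M$ in $H$, and in Step 2 replace $P_{j+1}$ by
$$
(1-\chi)\gamma_j+\chi\Big(e^{s\Delta}\gamma_j+\sum c_lb_l\Big).
$$
The corrections $\chi b_l$ suffice, since $\chi=1$ on $G_{j+1}$. The resulting $\gamma_{j+1}$ is smooth on $K_{j+1}$ and equals $M$ near $\overline H$. In place of (\ref{complex}), we require for $j\geq2$ that $\gamma_{j+1}-\gamma_j$ have norm at most $2^{-j}$ in $C^j(\overline{D_{j-1}})$.

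The limit $\gamma$ is smooth in $\Omega$ and lies between two positive constants. The metric $\gamma^{2/(n-2)}dx^2$ on $\Omega\setminus H$ and the metric of $\mathcal M'$ join to a metric $g$ on $\mathcal M$. It is uniformly elliptic and smooth in the interior, and $\Lambda_g=\Lambda$. \qed

\end{document}
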